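\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pr}{\partial}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sN}{\mathsf{N}}

\title[Analyticity of Type I singular sets]{Analyticity of the singular set of Type I mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the singular set of a Type I mean curvature flow of closed immersed $n$-manifolds, in any codimension, is a real-analytic $(n-1)$-manifold outside a closed set of dimension at most $n-2$. No convexity is assumed. The same method applies to every stratum modelled on cylinders over integrable closed shrinkers, which include all mean convex ones. In place of a {\L}ojasiewicz inequality for the cylinder, we use holomorphic extension of the flow along its axis.
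\end{abstract}
\maketitle

\section{Introduction}

A self-shrinker is a solution $\Sigma^n\subset\R^N$ of $\mathbf H+\frac12x^\perp=0$, where $\mathbf H$ is the mean curvature vector. Shrinkers are the blowups of mean curvature flow, and those with a Euclidean factor model the flow along the higher dimensional parts of its singular set. {\L}ojasiewicz inequalities give uniqueness of blowups at compact shrinkers \cite{Sch}, at round cylinders \cite{CM15,CM19} and at cylinders over Abresch--Langer curves \cite{Z20,Z21}. A main use of uniqueness is to describe the singular set, and for round cylinders this was done in \cite{CM16,SWX}. In this paper we determine the top dimensional part of the singular set of an arbitrary Type I flow, where the cylinders need not be round, stable or embedded.

Throughout, $M^n$ is closed, $n\ge2$, and $X:M\times[-1,0)\to\R^N$ is a mean curvature flow of immersions satisfying the Type I bound
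\begin{equation}\label{eq:typeI}
|A|^2\le \Lambda/|t|.
\end{equation}
The maps $X_t$ converge uniformly to a continuous map $X_0$. The singular set $\cS\subset X_0(M)$ consists of the points near which $|A|$ is unbounded as $t\to0$. Dimension always means Hausdorff dimension.

\begin{theorem}\label{thm:main}
The singular set is a disjoint union $\cS=\cS_{\rm an}\cup\cS'$. Here $\cS_{\rm an}$ is an embedded real-analytic $(n-1)$-dimensional submanifold of $\R^N$, possibly empty, and $\cS'$ is compact with $\dim\cS'\le n-2$.
\end{theorem}

In particular $\dim\cS$ never lies strictly between $n-2$ and $n-1$. For surfaces, a singular set of positive dimension contains an analytic arc.

Theorem \ref{thm:main} follows from a result on all strata. Near each $x\in X_0(M)$ the flow is a finite union of \emph{sheets}, and the blowups of each sheet are connected (Section \ref{sec:sheets}). We say that a sheet $U$ \emph{collapses analytically in dimension $k$} if two conditions hold. First, near $x$ the set $X_0(U)$ is an embedded real-analytic $k$-manifold $\mathcal R$. Second, at each $y\in\mathcal R$ the sheet has a unique blowup, which is a cylinder with axis $T_y\mathcal R$ over a closed shrinker. A closed shrinker is \emph{integrable} if it lies in a smooth family of shrinkers whose tangent space consists of all its Jacobi fields.

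\begin{theorem}\label{thm:strata}
For $1\le k\le n-1$ there is a set $\mathcal Z_k$ with $\dim\mathcal Z_k\le k-1$ and the following property. For each $x\in\cS\setminus\mathcal Z_k$ there is a sequence of scales along which every sheet at $x$ has a blowup that splits off $\R^k$. If this blowup is $\Gamma\times\R^k$ with $\Gamma$ closed and integrable, then the sheet collapses analytically in dimension $k$.
\end{theorem}

Uniqueness of the blowup is part of the conclusion and is not assumed. Round spheres and all closed shrinking curves, including multiple covers, are integrable in every codimension. Hence the theorem covers every mean convex shrinking cylinder.

\begin{corollary}\label{cor:mc}
Let $N=n+1$ and let $X$ be mean convex. For each singular sheet there is a $k$ such that all its blowups have the form $\Gamma\times\R^k$ with $\Gamma$ closed. If $k\ge1$ and $x\notin\mathcal Z_k$, the sheet collapses analytically in dimension $k$.
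\end{corollary}

Products show that Theorem \ref{thm:main} is sharp. Let $\Gamma$ be a closed shrinker, and let $M'_t$ be a closed embedded flow that is smooth up to time $0$. Then $\sqrt{-t}\,\Gamma\times M'_t$ is Type I, with singular set $\{0\}\times M'_0$. If $\Gamma$ is a curve, this is a curved analytic $(n-1)$-manifold. If $\Gamma$ is a surface, it has dimension exactly $n-2$.

The closest earlier results concern round cylinders in codimension one. There Colding and Minicozzi \cite{CM16} placed the strata of the singular set in Lipschitz submanifolds. Sun, Wang and Xue \cite{SWX} improved this to $C^{2,\alpha}$ submanifolds, up to sets of lower dimension. They asked whether the singular set actually fills such a submanifold, a question that goes back to White \cite{W02}; see also the conjecture in \cite{G}. Tsiamis \cite{T} showed that, for suitable smooth metrics arbitrarily close to the Euclidean one, any closed subset of the axis can be the singular set of a mean convex flow. Results that force the axis to be filled should therefore depend on the analyticity of the ambient space, as ours do. The papers \cite{CM16,SWX} allow Type II singularities, which we do not. We also prove nothing about non-integrable or noncompact cross-sections, or about uniqueness of blowups at points of $\mathcal Z_k$.

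The idea is to view the flow near a cylinder as a family of cross-sections, and to extend this family holomorphically in the axial variable $z$ (Section \ref{sec:tubes}). Once the domain of extension is much wider than the cross-section, the slices evolve almost independently. If an unstable mode vanishes to finite order in $z$, then nearby points of almost the same density must lie close to the zero set of an analytic function. This fails at all points outside a set of dimension $k-1$, and at those points the domain shrinks more slowly than any power of $|t|$ (Section \ref{sec:flat}). The main step, in Section \ref{sec:collapse}, shows that the domain then does not shrink to a point at all. Section \ref{sec:prelim} contains preliminaries, and the theorems are deduced in Section \ref{sec:proofs}.

Several ingredients are adapted from elsewhere. The extension uses Angenent's parameter trick \cite{An}. Section \ref{sec:flat} combines dimension reduction \cite{F,W97} with a three-annulus argument, in the spirit of Simon's work on cylindrical tangent cones \cite{Si}. Section \ref{sec:collapse} uses a Lyapunov--Perron iteration that is stopped after finitely many steps, as in Neishtadt's averaging theorem \cite{N}. Expansions to arbitrary finite order near round cylinders were developed by Bamler and Lai \cite{BL}. Here the order has to grow with time.

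\section{Preliminaries}
\label{sec:prelim}

We write $\tau=-\log(-t)$ and $r=r(\tau)=e^{-\tau/2}$. The rescaled flow about $x$ is the immersed submanifold $M^x_\tau=r^{-1}(X_t(M)-x)$. The Gaussian area is $F(\Sigma)=(4\pi)^{-n/2}\int_\Sigma e^{-|x|^2/4}$.

We use the following standard facts \cite{H90,E}. By \eqref{eq:typeI},
\begin{equation}\label{eq:bounds}
|X_t-X_0|\le C_0r,\qquad |\nabla^jA|\le C_jr^{-1-j}\quad(\tau\ge1).
\end{equation}
Huisken's monotonicity formula bounds the area ratios. So if $y_i\in X_0(M)$ and $\tau_i\to\infty$, the flows $M^{y_i}_{\tau_i+\tau}$ subconverge smoothly to a rescaled flow of complete, properly immersed submanifolds with bounded curvature. If $y_i=x$ for all $i$, the limit is a stationary shrinker, called a blowup at $x$. The density $\Theta(x)=\lim_{\tau\to\infty} F(M_\tau^x)$ is upper semicontinuous.

\subsection{Sheets}
\label{sec:sheets}

Let $U\subset M$ be open with $x\notin X_0(\pr U)$. At late times $X|_U$ has no boundary near $x$. So the monotonicity formula holds for it, up to errors that tend to zero uniformly for centres near $x$. Its density $\Theta_U$ is upper semicontinuous near $x$, is at least $1$ on $X_0(U)$, and vanishes elsewhere.

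It follows that $X_0^{-1}(x)$ cannot be split into more than $\Theta(x)$ disjoint nonempty compact sets, so it has finitely many components. The \emph{sheets} at $x$ are disjoint open neighbourhoods of these components. Near $x$, the flow is the union of its sheets and $\Theta$ is the sum of their densities.

\begin{lemma}\label{lem:sheet}
Every blowup of a sheet $U$ at $x$ is connected. If one of them is a plane, then $U$ has bounded curvature near $x$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be a blowup along $\tau_i$, write $r_i=r(\tau_i)$, and fix $K\gg C_0$. By \eqref{eq:bounds}, the connected set $U\cap X_0^{-1}(x)$ lies in one component $U_i$ of $U\cap X_{t_i}^{-1}(B_{Kr_i}(x))$. Along a subsequence the $U_i$ converge into one component $\Sigma'$ of $\Sigma$. The boundary of $U_i$ stays outside $B_{(K-2C_0)r_i}(x)$ at all later times. Local monotonicity therefore gives
\[
F(\Sigma)=\Theta_U(x)=\Theta_{U_i}(x)\le F(\Sigma')+o(1)\qquad\text{as }K\to\infty.
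\]
Every component has $F\ge1$, so $\Sigma=\Sigma'$. If $\Sigma$ is a plane then $\Theta_U(x)=1$, and White's local regularity theorem \cite{W05} applies.
\end{proof}

\begin{lemma}\label{lem:near}
Let $y_i\to x$ with $\liminf\Theta(y_i)\ge\Theta(x)$, and let $\tau_i\to\infty$. For each sheet $U$ at $x$ we have $y_i\in X_0(U)$ for large $i$, and the rescalings of $U$ about $y_i$ at time $\tau_i$ subconverge to a shrinker.
\end{lemma}
\begin{proof}
The density of each sheet is upper semicontinuous, so $\Theta_U(y_i)\to\Theta_U(x)\ge1$. At a fixed large time $\tau_0$, the Gaussian area of $U$ about $y_i$ converges to that about $x$, which is close to $\Theta_U(x)$. By monotonicity, the limit flow has constant Gaussian area.
\end{proof}

\subsection{Thick points}

Call $x\in X_0(M)$ \emph{$k$-thick} if there are scales $\rho_i\to0$ and compact sets $Y_i\subset \bar B_{\rho_i}(x)$ such that
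\[
\inf_{Y_i}\Theta\ge\Theta(x)-1/i,\qquad \rho_i^{-1}(Y_i-x)\to Y_\infty,\qquad \dim Y_\infty>k-1,
\]
where the convergence is in Hausdorff distance. Let $\mathcal Z_k$ be the set of points of $X_0(M)$ that are not $k$-thick.

\begin{lemma}\label{lem:thick}
We have $\dim\mathcal Z_k\le k-1$. At a $k$-thick point, every blowup along $\tau_i=-2\log\rho_i$ is invariant under translations by the span of $Y_\infty$, which has dimension at least $k$.
\end{lemma}
\begin{proof}
Fix $s>k-1$. At $\mathcal H^s$-almost every point of a set, the upper density of its Hausdorff content $\mathcal H^s_\infty$ is at least $2^{-s}$ \cite[2.10.19]{F}. Apply this to the sets $\{\Theta\ge a\}$ with $a>0$ rational. The content is upper semicontinuous under Hausdorff convergence of compact sets, so $\mathcal H^s(\mathcal Z_k)=0$.

Let $\Sigma$ be a blowup along $\tau_i$ and let $y\in Y_\infty$. By Lemma \ref{lem:near}, $\Sigma-y$ is also a shrinker. Hence $y^\perp=0$ on $\Sigma$.
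\end{proof}

\subsection{Jacobi fields}

On a closed shrinker $\Gamma$, the Jacobi operator on normal fields is
\[
L=\Delta^\perp-\tfrac12\nabla^\perp_{x^T}+\tfrac12+\langle\cdot,A_{ab}\rangle A_{ab}.
\]
It is self-adjoint for the Gaussian weight. We say that $\nu$ is an eigenvalue if $Lw=\nu w$. The translation fields $e^\perp$ have eigenvalue $\frac12$, and $\mathbf H$ has eigenvalue $1$.

\begin{lemma}\label{lem:integrable}
Round spheres and closed shrinking curves are integrable in every codimension.
\end{lemma}
\begin{proof}
We check that every Jacobi field comes from a rotation. On $\mathbb S^q_{\sqrt{2q}}$ the eigenvalues are $1-l(l+q-1)/2q$ in the radial direction, and these never vanish. In the other normal directions they are $\frac12-l(l+q-1)/2q$. These vanish only for $l=1$, which gives rotations.

A closed shrinking curve is planar, and covers a circle or an Abresch--Langer curve \cite{AL}. In each direction normal to the plane, the Jacobi equation is a second order ODE. Both planar coordinates solve it, and they give rotations. In the plane, on a covered circle, the equation is $f''+2f=0$ in the angle variable. This has no nonzero solution with period in $2\pi\mathbb N$. On an Abresch--Langer curve traversed once, the rotation field spans the periodic solutions \cite[Proposition 2.1]{Z21}. The monodromy of the ODE is therefore a nontrivial unipotent matrix, and so are its powers. Thus no new solutions appear on a cover.
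\end{proof}

\section{Holomorphic tubes}
\label{sec:tubes}

In Sections \ref{sec:tubes}--\ref{sec:collapse} we fix one sheet at $x=0$, and $M_\tau$ denotes its rescaling. We also fix a cylinder $\cC=\Gamma\times\R^k\subset\R^{N-k}\times\R^k$ with $\Gamma$ closed and integrable, and use coordinates $(\mathring x,z)$. Times $\tau$ are large and radii $d$ are small, so the boundary of the sheet plays no role. Constants may depend on $\Gamma$ and on the flow.

\subsection{The equation for the slices}

Let $\mathcal T\cong\R^{N-k}$ be the space of translation fields on $\Gamma$, and let $\mathcal K=\ker L$. Let $\mathcal H$ be the orthogonal complement of $\mathcal T\oplus\mathcal K$. Fix $\alpha\in(0,1)$.

We say that the sheet is a \emph{tube} over $B_d\subset\R^k$ at time $\tau$ if its part in $\{|\mathring x|<d,\,|z|<d\}$ is parametrised by
\[
\Gamma\times B_d\ni(\theta,z)\longmapsto\big(c(z,\tau)+r\,(\theta+v(\theta,z,\tau)),\ z\big),
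\]
where $v$ is a small normal field on $\Gamma$ with $v\perp\mathcal T$. By the implicit function theorem, any slice close to a translate of $r\Gamma$ has this form. The pair $(c,v)$ is unique up to the deck transformations of $\Gamma$. We continue one choice by continuity, and nothing below depends on it.

Let $D$ be the derivative in $z$, and set
\[
\pr=rD,\qquad p=Dc.
\]
Let $g$ be the Gram matrix of the vectors $(\nabla_a(\theta+v),0)$ and $(p_i+\pr_iv,e_i)$. Put
\[
Z_{ab}=\nabla_a\nabla_b(\theta+v),\qquad Z_{ai}=\nabla_a\pr_iv,\qquad Z_{ij}=\pr_ip_j+\pr_i\pr_jv.
\]
Let $\pi_v$ be the projection of $\R^{N-k}$ onto the normal space of $\Gamma$ along the tangent space of $\theta+v$. A vector $(\xi,0)$ is tangent to the tube exactly when $\pi_v\xi=0$. So mean curvature flow reads
\[
\pi_v(r^{-1}c_\tau)+v_\tau=\pi_v\big(\tfrac12(\theta+v)+g^{AB}Z_{AB}\big).
\]
Projecting onto $\mathcal T$ determines $c_\tau$, and we obtain
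\begin{equation}\label{eq:cv}
c_\tau=r\,\mathsf B,\qquad v_\tau=\mathsf G .
\end{equation}
Here $\mathsf B$ and $\mathsf G$ are analytic functions of $(p,v,\pr p,\pr v,\pr^2v)$ near $0$, with $C^{2,\alpha}(\Gamma)$ norms on the arguments and the $C^\alpha(\Gamma)$ norm on $\mathsf G$. Their linear parts are $\sum\pr_ip_i$ and $Lv+\sum\pr_i^2v$. The centre $c$ enters only through its derivatives, and $p_\tau=\pr\mathsf B$.

Let $\mathsf G_0(p,v)$ be $\mathsf G$ with all $\pr$-derivatives set to zero. For small $p$ and $b\in\mathcal K$, there is a unique small $V(p,b)\in b+\mathcal H$ for which the $\mathcal H$-component of $\mathsf G_0(p,V)$ vanishes, and $V$ is analytic. In fact
\[
\mathsf G_0(p,V(p,b))=0.
\]
To see this, take a shrinker $\Gamma'$ in the integrating family and rotate $\Gamma'\times\R^k$ so that its axis is the graph of $p$. Its slices solve $\mathsf G_0=0$. By integrability, the resulting pairs $(p,b)$ fill a real neighbourhood of $0$.

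We now write $v=V(p,b)+w$ with $w\in\mathcal H$, and set
\[
\zeta=(p,b),\qquad u=(\zeta,w),\qquad \pr^*u=(\pr u,\pr^2u,\pr^3u),\qquad \bu=(u,\pr^*u).
\]
All spaces are complexified, and $|w|$ denotes the $C^{2,\alpha}(\Gamma)$ norm. The system becomes
\begin{equation}\label{eq:u}
(\zeta_\tau,\ w_\tau-Lw)=\sN(\bu)=\mathsf P(\bu)\,w+\mathsf Q(\bu)\,\pr^*u,\qquad \mathsf P(0)=0.
\end{equation}
The coefficients $\mathsf P,\mathsf Q$ are holomorphic and operator valued near $0$. Forcing terms such as $\sN$ are always measured in $C^\alpha(\Gamma)$. For small arguments,
\begin{equation}\label{eq:diff}
|\sN(\bu)-\sN(\tilde\bu)|\le C|\bu||w-\tilde w|+C(|\tilde w|+|\pr^*\tilde u|)|\bu-\tilde\bu|+C|\pr^*(u-\tilde u)|.
\end{equation}
The uniqueness of $V$ also gives the following.
\begin{equation}\label{eq:static}
\text{If a shrinker is a tube with $u$ small and constant, then $w=0$.}
\end{equation}

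Write $w=w^++w^-$ for the positive and negative spectral parts of $w$. Then $w^+=\sum_{\nu>0}w^\nu$ is a finite sum of eigenfields. Choose $\chi\in(0.35,0.4)$ so that no positive eigenvalue is an integer multiple of $\chi$. Then choose $\kappa\in(0,0.01)$ so that
\begin{equation}\label{eq:gap}
|\nu-i\chi|\ge4\kappa\quad\text{for all eigenvalues $\nu$ on $\mathcal H$ and all integers $i\ge0$.}
\end{equation}

Suppose $w_\tau=Lw+f$ on $[\tau_1,\tau_2]$. Maximal regularity in spatial H\"older norms \cite[Chapters 4 and 5]{L} gives $\sup|w|\le C(|w(\tau_1)|+\sup|f|)$, with $C$ depending on $\tau_2-\tau_1$. Now let $\varpi>0$ be a weight with $|\varpi'|\le2\kappa\varpi$. Integrating $w^-$ forwards and $w^+$ backwards gives
\begin{equation}\label{eq:linear}
\sup\frac{|w|}{\varpi}\le C\Big(\frac{|w^-(\tau_1)|}{\varpi(\tau_1)}+\frac{|w^+(\tau_2)|}{\varpi(\tau_2)}+\sup\frac{|f|}{\varpi}\Big),
\end{equation}
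with $C$ independent of the interval. The estimate for $w^-$ alone does not involve $w^+$.

\subsection{Holomorphic extension}

From now on $B_\varrho$ also denotes balls in $\C^k$. For a small constant $\mu>0$, fixed in the next proof, let
\[
\Omega_d=\bigcup_{x\in\R^k,\ |x|<d}\{z\in\C^k:|z-x|<\mu(d-|x|)\}.
\]
This is the ball of radius $d$ for the real norm $\inf_{x\in\R^k}(|x|+\mu^{-1}|z-x|)$ on $\C^k$. Thus $B_{\mu d}\subset\Omega_d\subset B_d$, and $\Omega_d\cap\R^k$ is the real ball of radius $d$. Points of $\Omega_{d'}$ have distance at least $\mu(d-d')$ from $\pr\Omega_d$.

Fix a large constant $R_*$. For $d\ge R_*r$ define
\[
E(d,\tau)=\sup_{\Omega_d}|u(\cdot,\tau)|
\]
if the sheet is a tube over the real ball of radius $d$ and $u$ extends holomorphically to $\Omega_d$. Otherwise put $E=\infty$. By \eqref{eq:bounds} the sheet meets the closed ball of radius $C_0r$ about the origin. So when $E$ is small, $|c(0,\tau)|\le Cr$ and the tube lies in $\{|\mathring x|<d/4\}$. In that range $E$ is nondecreasing in $d$.

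We say that $M_\tau$ is \emph{$\delta$-close} if, in the ball of radius $1/\delta$, it is a normal graph over $\cC$ with $C^2$ norm at most $\delta$. By \eqref{eq:bounds}, all higher derivatives then tend to zero with $\delta$.

\begin{lemma}\label{lem:extend}
\begin{enumerate}
\item Given $\epsilon',T>0$, there are $\epsilon,K>0$ with the following property. If $E(d,\tau)\le\epsilon$ and $d\ge(K+R_*)r$, then $E(d-Kr(\tau),\tau')\le\epsilon'$ for all $\tau'\in[\tau,\tau+T]$.
\item Given $R\ge R_*$ and $\epsilon>0$, there is $\delta>0$ with the following property. If $M_{\tau'}$ is $\delta$-close for $\tau'\in[\tau-1,\tau]$, then $E(Rr,\tau)\le\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By iteration we may take $T=1$. Rescale so that the time interval is $[0,1]$ and $r(0)=1$, and write $R$ for the rescaled $d$.

We first control the real solution. Given $\eta>0$, we claim that for small $\epsilon$ and large $K$ the sheet remains a tube over $|z|<R-K/8$, and that $v$, $Dc$ and their derivatives of order at most $6$ are bounded by $\eta$. If the bounds failed along a sequence with $\epsilon\to0$ and $K\to\infty$, we could recentre at the offending slices and pass to a limit using \eqref{eq:bounds}. The limit would be a complete flow with bounded curvature starting from $\cC$. By the uniqueness theorem of Chen and Yin \cite{CY} it is the shrinking cylinder, a contradiction. No other part of the sheet enters the region, because points move by at most $2C_0$.

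Put $h=(c,v)$, let $h_0$ be its initial value, and write \eqref{eq:cv} as $h_\tau=\mathsf F(h)$. The linear part of $\mathsf F$ is
\[
\mathsf L(c,v)=(e^{-\tau}\Delta_zc,\ e^{-\tau}\Delta_zv+Lv).
\]
By mollification, choose a smooth function $\psi$ on $\R^k$ with
\[
(R-K-|x|)_+\le\psi\le(R-K/2-|x|)_+,
\]
whose derivatives are bounded independently of $R$ and $K$. For $\lambda\in\C^k$ with $|\lambda|<\mu$, put $\Psi(x)=x+\lambda\psi(x)$. Let $\mathsf F_\lambda$ be $\mathsf F$ with $D$ replaced by $(D\Psi)^{-T}D$. For real $\lambda$, the function $h\circ\Psi$ solves $h^\lambda_\tau=\mathsf F_\lambda(h^\lambda)$.

We solve this equation for complex $\lambda$ on $\Gamma\times\{|x|<R-K/4\}\times[0,1]$, in the form
\[
h^\lambda=h+(h_0\circ\Psi-h_0)+\hat h,
\]
with $\hat h=0$ on the parabolic boundary. The function $h_0\circ\Psi$ is defined by hypothesis, and Cauchy's estimates control its derivatives. The equation is
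\[
\hat h_\tau-\mathsf L\hat h=\mathsf F_\lambda(h^\lambda)-\mathsf F(h)-\mathsf L\hat h.
\]
Work in the usual parabolic H\"older spaces. At $\hat h=0$ the right side has norm $O(\epsilon+\eta)$, since $\mathsf F_\lambda$ vanishes when $v=0$ and $c$ is constant. Its Lipschitz constant in $\hat h$ is $O(\mu+\epsilon+\eta+\|\hat h\|)$. It vanishes at the corner of the domain, since $\psi=0$ near the lateral boundary. The Schauder constant of $\pr_\tau-\mathsf L$ does not depend on $R$. So we can fix $\mu$, depending only on $\Gamma$ and $k$, such that the contraction principle gives a unique small solution. It has norm $O(\epsilon+\eta)$ and is holomorphic in $\lambda$.

For real $\lambda$, uniqueness gives $h^\lambda=h\circ\Psi$. Hence $\lambda\mapsto h^\lambda(\cdot,x,\tau)$ extends $h$ holomorphically to the complex ball of radius $\mu\psi(x)$ about $x$. If two such balls intersect, the intersection is convex and contains a real open set, so the extensions agree. The balls cover $\Omega_{R-K}$. On them, $v$ and $p=(D\Psi)^{-T}Dc^\lambda$ are $O(\epsilon+\eta)$.

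(2) Argue in the same way on $[\tau-1,\tau]$, rescaled to $[0,1]$, with $R+K$ in place of $R$. Use $\Psi=x+\tau\lambda\psi(x)$ and $h^\lambda=h+\hat h$. Only real initial data are needed now. The equation acquires the first order term $\psi\,\lambda\cdot(D\Psi)^{-T}Dh^\lambda$, which we include in the linear operator. The principal part is still within $O(\mu)$ of that of $\mathsf L$, so the operator is invertible, with a bound depending on $R$. The inhomogeneous term tends to zero with $\delta$, and the rest of the argument is unchanged.
\end{proof}

By analytic continuation, \eqref{eq:u} holds at complex points $z$. Away from $\pr\Omega_d$ the terms $\pr^*u$ are small, and the slices nearly decouple.

\begin{lemma}\label{lem:slice}
For each $T$ there are $\epsilon_T$ and $C_T$ with the following property. Suppose that $E(d,\tau)\le\epsilon\le\epsilon_T$, $\ell\ge C_T$ and $d\ge(\ell+R_*)r$. Then for $0\le\sigma\le T$ we have $E(d-\ell r(\tau),\tau+\sigma)\le C_T(\epsilon+\ell^{-1})$. Moreover, pointwise on $\Omega_{d-\ell r(\tau)}$,
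\begin{equation}\label{eq:slice}
\big|u(\tau+\sigma)-(\zeta(\tau),e^{\sigma L}w(\tau))\big|\le C_T\big(\epsilon|w(\tau)|+\ell^{-1}\big).
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:extend}(1) with a small $\epsilon'=\epsilon'(T)$, and take $\ell\ge2K$. On the smaller domain $|u|\le\epsilon'$, and $|\pr^*u|\le C/\ell$ by Cauchy's estimates. Then \eqref{eq:u} gives
\[
\sup_\sigma|w|\le C_T\big(|w(\tau)|+(\epsilon'+\ell^{-1})\sup_\sigma|w|+\ell^{-1}\big),
\]
and the middle term can be absorbed. Integrating the equation for $\zeta$ gives $|\bu|\le C_T(\epsilon+\ell^{-1})$. Hence $|\sN|\le C_T(\epsilon|w(\tau)|+\ell^{-1})$, and \eqref{eq:slice} follows.
\end{proof}

For a holomorphic function $f$ of $z$, let $f_j$ be the homogeneous part of degree $j$ of its Taylor series at $0$. Let $|f_j|$ be the supremum of its norm over the complex unit ball. Then
\[
|f_j|\le\varrho^{-j}\sup_{B_\varrho}|f|,\qquad |Df_j|\le Cj|f_j|.
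\]

\section{Flatness at thick points}
\label{sec:flat}

We call the sheet \emph{flat} if
\begin{equation}\label{eq:flat}
\lim_{\tau\to\infty}E(e^{-\beta\tau},\tau)=0\qquad\text{for every }\beta\in(0,\tfrac12).
\end{equation}

\begin{proposition}\label{prop:flat}
Suppose that $0$ is $k$-thick, and that $M_{\tau_i}\to\cC$ along the associated times $\tau_i=-2\log\rho_i$. Then the sheet is flat.
\end{proposition}

We need two lemmas. The first says that the cylinder cannot drift while the rescaled tube widens exponentially.

\begin{lemma}\label{lem:drift}
There is $\epsilon_1>0$ with the following property. Let $\sigma_i\to\infty$ and $\sigma_i'-\sigma_i\to\infty$, and let $c_0>0$. Suppose that for each $\tau\in[\sigma_i,\sigma_i']$ we have $E(Rr,\tau)\le\epsilon_1$ for some $R\ge c_0e^{(\tau-\sigma_i)/4}$. Suppose that $M_{\sigma_i}\to\Sigma$ and $M_{\sigma_i'}\to\Sigma'$. If one of $\Sigma,\Sigma'$ is $\cC$, then so is the other.
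\end{lemma}
\begin{proof}
For every fixed $S$ we also have $M_{\sigma_i+S}\to\Sigma$. By Cauchy's estimates, $\Sigma$ and $\Sigma'$ are therefore tubes over $\R^k$ with $u$ constant. By \eqref{eq:static}, both have $w=0$.

Evaluate \eqref{eq:u} at $z=0$. For $S$ large, on $[\sigma_i+S,\sigma_i']$ we have
\[
|\sN|\le C\epsilon_1|w|+Ce^{-(\tau-\sigma_i)/4}.
\]
Use \eqref{eq:linear} with $\varpi=e^{-\kappa(\tau-\sigma_i-S)}+e^{-\kappa(\sigma_i'-\tau)}$, and absorb the first term. This gives $|w|\le Cm_i\varpi$, where
\[
m_i=|w(\sigma_i+S)|+|w(\sigma_i')|+e^{-S/4}.
\]
Integrating the equation for $\zeta$ gives $|\zeta(\sigma_i+S)-\zeta(\sigma_i')|\le Cm_i$. Let $i\to\infty$ and then $S\to\infty$. We find that $\Sigma$ and $\Sigma'$ have the same $u$, so they are translates. A translate of $\cC$ that is a shrinker equals $\cC$.
\end{proof}

Now fix $\beta\in(0,\frac14)$ such that $\nu/\beta$ is not an integer for any eigenvalue $\nu>0$. Let $\mathcal I$ be the finite set of pairs $(\nu,j)$ with $1\le j<\nu/\beta$. These index the Taylor coefficients that grow on a domain shrinking like $e^{-\beta\tau}$. Put
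\[
\cM(d,\tau)=\max_{(\nu,j)\in\mathcal I}|w^\nu_j(\tau)|\,d^j,\qquad K_0=|\mathcal I|+1.
\]
Given $\epsilon$ and $R_0$, call $(d,\tau)$ \emph{admissible} if
\[
d\ge R_0r,\qquad E(d,\tau)\le K_0\epsilon,\qquad \cM(d,\tau)\le\epsilon.
\]
Call it \emph{saturated} if in addition $\cM(d,\tau)=\epsilon$. The second lemma says that saturation persists.

\begin{lemma}\label{lem:step}
Choose in turn $T=T(\beta)$ large, $\epsilon$ small, $R_0$ large and $\delta$ small. Let $(d,\tau)$ be admissible, and let the flow be $\delta$-close on $[\tau,\tau+T]$. Let $d'$ be the largest number with
\[
d'\le e^{-\beta T}d,\qquad \cM(d',\tau+T)\le\epsilon.
\]
Then $(d',\tau+T)$ is admissible and $d'\ge d/C_T$. If $(d,\tau)$ is saturated, then so is $(d',\tau+T)$.
\end{lemma}
\begin{proof}
Use Lemma \ref{lem:slice} with $\ell=d/2r$. On $\Omega_{d/2}$, the error in \eqref{eq:slice} is at most $C_T(\epsilon^2+R_0^{-1})$. By our order of choices, this is as small a multiple of $\epsilon$ as we wish. We write $o(\epsilon)$ for such terms. Cauchy's estimates give
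\[
|w_j^\nu(\tau+T)-e^{\nu T}w_j^\nu(\tau)|\,d^j=o(\epsilon)\qquad\text{for }(\nu,j)\in\mathcal I.
\]
This implies $d'\ge d/C_T$. If $(d,\tau)$ is saturated, it also gives $\cM(e^{-\beta T}d,\tau+T)>\epsilon$, because $\nu>\beta j$ on $\mathcal I$. So in that case $\cM(d',\tau+T)=\epsilon$.

Next we check that $d'\ge R_0r(\tau+T)$. If $d'=e^{-\beta T}d$, this holds because $\beta<\frac12$. Otherwise $|w_j^\nu(\tau+T)|d'^j=\epsilon$ for some pair in $\mathcal I$. The claim then follows because $r^j|w_j^\nu|$ tends to zero with $\delta$.

It remains to bound $u(\tau+T)$ on $\Omega_{d'}\subset B_{d'}$. The terms indexed by $\mathcal I$ contribute at most $|\mathcal I|\epsilon$. The constant term is $o(\epsilon)$, by $\delta$-closeness. For the rest, use \eqref{eq:slice} and the Schwarz lemma on $B_{\mu d}$. The nonconstant part of $(\zeta,e^{TL}w^-)$ contributes at most $Ce^{-\beta T}K_0\epsilon$. Let $j_\nu$ be the least integer greater than $\nu/\beta$. The terms of degree at least $j_\nu$ in $e^{\nu T}w^\nu$ contribute at most $Ce^{(\nu-\beta j_\nu)T}K_0\epsilon$. These constants $C$ do not depend on $T$, so for large $T$ the total is at most $K_0\epsilon$.
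\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Fix $\beta,T,\epsilon,R_0,\delta$ as in Lemma \ref{lem:step}. We may assume that $R_0\ge4e^{T/2}$. We may also assume, by Lemma \ref{lem:extend}(2), that $(R_0r,\tau)$ is admissible and unsaturated whenever the flow is $\delta$-close on $[\tau-1,\tau]$. Between two steps of Lemma \ref{lem:step}, Lemma \ref{lem:slice} gives
\begin{equation}\label{eq:between}
E(d/2,\tau+\sigma)\le C_T\epsilon\le\epsilon_1\qquad(0\le\sigma\le T).
\end{equation}

Let $I_i$ be the maximal interval containing $\tau_i$ on which the flow is $\delta$-close. Its endpoints $\sigma_i^\pm$ satisfy $|\sigma_i^\pm-\tau_i|\to\infty$. By maximality, $\cC$ is not a blowup along any sequence of finite endpoints tending to infinity.

Take any $\sigma_i\ge\sigma_i^-+2$ with $\tau_i-\sigma_i\to\infty$. Starting from $(R_0r(\sigma_i),\sigma_i)$, apply Lemma \ref{lem:step} repeatedly. We claim that, for large $i$, the process continues until $d<4\rho_i$, and that no pair with $d\ge4\rho_i$ is saturated.

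Suppose first that, for infinitely many $i$, the process reaches the end of $I_i$ while $d\ge4\rho_i$. Then \eqref{eq:between} holds on $[\tau_i,\sigma_i^+]$, with radius at least $\rho_i=e^{(\tau-\tau_i)/2}r(\tau)$. By Lemma \ref{lem:drift}, the blowup along $\sigma_i^+$ is $\cC$. This is a contradiction.

So there is a last pair $(d_i,\tau_i')$ with $d_i\ge4\rho_i$, and it satisfies $d_i\le4C_T\rho_i$. Since saturation persists, it suffices to show that this pair is unsaturated. Suppose it is saturated for infinitely many $i$. Then $d_i/r(\tau_i')\to\infty$. For otherwise $\tau_i'-\tau_i$ would be bounded along a subsequence, so $M_{\tau_i'}\to\cC$ and $\cM(d_i,\tau_i')\to0$.

After passing to a subsequence, the maps $z\mapsto w^+(\rho_iz,\tau_i')$ converge locally uniformly on $\Omega_4$ to a holomorphic map $f$ with values in a finite dimensional space. By saturation, $f\not\equiv0$. By Lemma \ref{lem:thick}, $Y_\infty$ lies in the closed unit ball of the axis $\R^k$. Take $y\in Y_\infty$, and points $y_i=(\mathring x_i,z_i)\in Y_i$ with $y_i/\rho_i\to y$. By Lemma \ref{lem:near}, the rescalings about $y_i$ at time $\tau_i'$ subconverge to a shrinker. The sheet passes within $C_0r(\tau_i')$ of $y_i$, so this shrinker is the limit of our tubes near $z_i$. Since $d_i/r(\tau_i')\to\infty$, Cauchy's estimates show that it has constant $u$. By \eqref{eq:static}, $w(z_i,\tau_i')\to0$.

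Thus $f$ vanishes on $Y_\infty$, and $\dim Y_\infty>k-1$. But the real zero set of a nonzero analytic map has dimension at most $k-1$. This proves the claim.

An unsaturated pair is obtained from its predecessor by $d'=e^{-\beta T}d$. So by the claim, $d/r$ grows at least like $e^{(\tau-\sigma_i)/4}$ up to time $\tau_i$. Suppose that $\sigma_i^-\to\infty$ along a subsequence. Take $\sigma_i=\sigma_i^-+2$. Lemma \ref{lem:drift} shows that the blowup along $\sigma_i^-$ is $\cC$, again a contradiction. Hence the $\sigma_i^-$ are bounded, and the flow is $\delta$-close at all late times.

Finally, take $\sigma_i$ to be one fixed late time. Since $\rho_i\to0$, the claim shows that no pair is ever saturated. By \eqref{eq:between},
\[
\limsup_{\tau\to\infty}E(e^{-\beta'\tau},\tau)\le C_T\epsilon\qquad\text{for }\beta<\beta'<\tfrac12.
\]
Here $T$ depends only on $\beta$, and both $\beta$ and $\epsilon$ may be taken arbitrarily small.
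\end{proof}

\section{Collapse of flat sheets}
\label{sec:collapse}

In this section the sheet is flat. Our goal is to bound $E(d,\tau)$ for a fixed $d>0$ and all late times. The obstacle is the growth of $w^+$, which we will control by $w^-$ on almost the whole domain.

\subsection{Taylor coefficients}

\begin{lemma}\label{lem:taylor}
For each $j\ge0$, $\zeta_j(\tau)$ is bounded and $e^{\kappa\tau}|w_j(\tau)|\to0$.
\end{lemma}
\begin{proof}
Let $\eta>0$. By \eqref{eq:flat} and Cauchy's estimates, each Taylor coefficient of $u$ and of $\mathsf P(\bu)$ is $O(e^{\eta\tau})$. Each coefficient of $\mathsf Q(\bu)\pr^*u$ is $O(e^{(\eta-1/2)\tau})$. Also $\mathsf P(\bu)\to0$ at $z=0$.

Assume inductively that $w_i=O(e^{-\kappa'\tau})$ for all $i<j$ and all $\kappa'\in(0,2\kappa)$. Then, for all such $\kappa'$,
\[
|\sN_j|\le o(1)|w_j|+O(e^{-\kappa'\tau}).
\]
Apply \eqref{eq:linear} with $\tau_1$ large and $\varpi=e^{-\kappa'\tau}+\eta e^{\kappa'\tau}$, and absorb the first term. Let $\tau_2\to\infty$ and then $\eta\to0$. This gives $w_j=O(e^{-\kappa'\tau})$. Hence $\sN_j$ is integrable, and $\zeta_j$ is bounded.
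\end{proof}

\subsection{The estimate for unstable modes}

\begin{proposition}\label{prop:key}
There are $\epsilon_2,\gamma\in(0,0.01)$ and $C$ such that the following holds for all sufficiently large $\tau_*$. Suppose that $d\ge e^{-\tau_*/100}$ and $E(d,\tau_*)\le\epsilon\le\epsilon_2$. Put $d'=(1-e^{-\gamma\tau_*})d$. Then
\[
\sup_{\Omega_{d'}}|w^+(\tau_*)|\le C\epsilon\sup_{\Omega_d}|w^-(\tau_*)|+e^{-\gamma\tau_*}.
\]
\end{proposition}
\begin{proof}
Set
\[
\sigma=\tau-\tau_*,\qquad r_*=r(\tau_*),\qquad J=\lfloor e^{\tau_*/100}\rfloor,\qquad s=\sup_{\Omega_d}|w^-(\tau_*)|.
\]
We construct an approximate solution $\tilde u$ that satisfies the estimate and is bounded on a fixed domain for all $\tau\ge\tau_*$. We then show that $u$ and $\tilde u$ have almost the same Taylor coefficients at $z=0$.

\smallskip
\emph{Step 1: the approximate solution.} Suppose $e^{\kappa\sigma}f$ is bounded on $[\tau_*,\infty)$. The linear system $(\zeta_\tau,w_\tau-Lw)=f$ has a unique bounded solution $\mathsf S(f)$ whose components $\zeta$ and $w^-$ agree with those of $u$ at time $\tau_*$. Its unstable part is obtained by integrating from infinity. By \eqref{eq:linear}, this solution satisfies
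\[
e^{\kappa\sigma}|w|\le C\big(s+\sup e^{\kappa\sigma}|f|\big),\qquad
|\zeta-\zeta(\tau_*)|+|w^+(\tau_*)|\le C\sup e^{\kappa\sigma}|f|.
\]
Put $\Omega^l=\Omega_{d-lJr_*}$. Let $\|u\|_l$ be the supremum of $|\zeta|+e^{\kappa\sigma}|w|$ over $\Omega^l\times[\tau_*,\infty)$. By Cauchy's estimates,
\[
e^{\kappa\sigma}|\pr^*u|\le CJ^{-1}\|u\|_l\qquad\text{on }\Omega^{l+1}.
\]
Define $u^0=0$, and $u^{l+1}=\mathsf S(\sN(\bu^l))$ on $\Omega^{l+1}$. For small $\epsilon_2$ and large $\tau_*$, induction using \eqref{eq:u} and \eqref{eq:diff} gives
\[
\|u^l\|_l\le C\epsilon,\qquad e^{\kappa\sigma}|w^l|\le C(s+J^{-1}),\qquad \|u^{l+1}-u^l\|_{l+1}\le2^{-l}.
\]
Take $\tilde u=u^{J+1}$, and let $d''=d-(J+2)Jr_*$. Note that $d-d''\le Ce^{-0.47\tau_*}d$. On $\Omega_{d''}$ the function $\tilde u$ solves \eqref{eq:u} up to an error of size $C2^{-J}e^{-\kappa\sigma}$, and
\begin{equation}\label{eq:approx}
|\tilde w^+(\tau_*)|\le C(\epsilon s+J^{-1}).
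\end{equation}

\smallskip
\emph{Step 2: a norm on Taylor series.} Let $\varrho_1=\mu d/16$. For $0\le\varrho\le\varrho_1$ define
\[
\omega_j(\tau)=\varrho^je^{-\chi(j-J)_+\tau},\qquad [f]=\sum_{j=0}^{2J}\sup_{\tau\ge\tau_*}\omega_j(\tau)|f_j(\tau)|.
\]
Since $\omega_{i+j}\le\omega_i\omega_j$, this seminorm is submultiplicative. Expanding $\mathsf P$ and $\mathsf Q$ in power series shows that \eqref{eq:diff} remains true with $[\,\cdot\,]$ in place of $|\cdot|$, provided that $[\bu]$ and $[\tilde\bu]$ are small. A factor $e^{\kappa\sigma}$ may be attached to the left side and to one factor of each term on the right. Also $[f]\le2\sup|f|$, where the supremum is over $B_{2\varrho_1}\times[\tau_*,\infty)$.

Let $\Xi=2^{-J}$ if $\varrho\ge e^{-\tau_*/20}$, and let $\Xi=e^{-\tau_*/4}$ otherwise. Suppose that $|f(\cdot,\tau)|\le1$ on the ball of radius $e^{-\tau/50}$ for all $\tau\ge\tau_*$. We claim that
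\begin{equation}\label{eq:derivative}
[e^{\kappa\sigma}\pr f]\le Ce^{-0.03\tau_*}[f]+C\Xi.
\end{equation}
The coefficient $f_j$ contributes at most $Cje^{-0.49\tau}\omega_{j-1}|f_j|$, and $|f_j|\le e^{j\tau/50}$. There are three cases.
\begin{itemize}
\item If $j\le2J$ and $\varrho\ge e^{-\tau/20}$, then $\omega_{j-1}\le e^{0.45\tau}\omega_j$. The contribution is at most $CJe^{-0.04\tau_*}\omega_j|f_j|$.
\item If $j\le2J$ and $\varrho<e^{-\tau/20}$, the contribution is at most $Cje^{-0.44\tau-0.03j\tau}$. These terms sum to at most $Ce^{-\tau_*/4}$, and they occur only when $\varrho<e^{-\tau_*/20}$.
\item If $j=2J+1$, then $\omega_{2J}\le e^{-0.35J\tau}$. The contribution is at most $CJe^{-0.3J\tau}\le2^{-J}$.
\end{itemize}
This proves \eqref{eq:derivative}.

\smallskip
\emph{Step 3: comparison at the centre.} Let $\hat u=(\hat\zeta,\hat w)=u-\tilde u$, and put
\[
Z(\varrho)=[\hat\zeta]+[e^{\kappa\sigma}\hat w].
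\]
By Lemma \ref{lem:taylor}, $Z$ is finite. It is a polynomial in $\varrho$, and hence continuous. The same lemma and \eqref{eq:flat} give $Z(0)\le C\epsilon+o(1)$, where $o(1)\to0$ as $\tau_*\to\infty$.

By flatness and Step 1, the functions $\hat u$, $\pr\hat u$ and $\pr^2\hat u$ satisfy the hypothesis of \eqref{eq:derivative}. Hence
\[
[e^{\kappa\sigma}\pr^*\hat u]\le o(1)Z+C\Xi.
\]
Put $f=(\hat\zeta_\tau,\hat w_\tau-L\hat w)$. This is $\sN(\bu)-\sN(\tilde\bu)$ plus the error from Step 1. So there is a fixed $\epsilon_3>0$ such that, whenever $Z\le\epsilon_3$,
\begin{equation}\label{eq:forcing}
[e^{\kappa\sigma}f]\le C(Z+\epsilon+o(1))Z+C\Xi.
\end{equation}

We now estimate $\hat u$ in terms of $f$, one coefficient at a time. The components $\hat\zeta$ and $\hat w^-$ vanish at time $\tau_*$, and each $\omega_j$ is nonincreasing in time. Forward integration therefore gives
\[
[\hat\zeta]+[e^{\kappa\sigma}\hat w^-]\le C[e^{\kappa\sigma}f].
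\]
For $\nu>0$, the bounded function $\varphi=e^{\kappa\sigma}\omega_j\hat w^\nu_j$ satisfies
\[
\varphi_\tau=\big(\nu+\kappa-\chi(j-J)_+\big)\varphi+e^{\kappa\sigma}\omega_jf^\nu_j.
\]
By \eqref{eq:gap}, the coefficient of $\varphi$ has modulus at least $3\kappa$. If it is positive, we integrate from infinity. If it is negative, then $j>J$, and we integrate from $\tau_*$. In that case $|\varphi(\tau_*)|\le C2^{-j}$, because $\hat u(\tau_*)$ is bounded on $B_{2\varrho_1}$. Summing over $\nu$ and $j$ gives
\[
Z\le C[e^{\kappa\sigma}f]+C2^{-J}.
\]
Choose $\epsilon_3$ small, and then $\epsilon_2\ll\epsilon_3$. By \eqref{eq:forcing}, the bound $Z\le\epsilon_3$ then implies $Z\le C\Xi<\epsilon_3/2$. By continuity this holds for all $\varrho\le\varrho_1$. Since $\varrho_1\ge e^{-\tau_*/20}$, we obtain $Z(\varrho_1)\le C2^{-J}$.

This controls the terms of degree at most $J$ in $\hat w^+(\tau_*)$. A term of degree $j>J$ is at most $C2^{-j}$ on $B_{\varrho_1}$. Hence
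\[
|\hat w^+(\tau_*)|\le C2^{-J}\qquad\text{on }B_{\varrho_1}.
\]

\smallskip
\emph{Step 4: propagation.} The map $\hat w^+(\tau_*)$ is holomorphic and bounded by $1$ on $\Omega_{d''}$. Apply Lemma \ref{lem:propagate} with $\xi=\frac12e^{-\gamma\tau_*}$, where $\gamma$ is so small that $\gamma C_\mu\le1/200$. We have $(1-\xi)d''\ge d'$, and so
\[
|\hat w^+(\tau_*)|\le\exp(-c\,e^{\tau_*/200})\qquad\text{on }\Omega_{d'}.
\]
Together with \eqref{eq:approx}, this proves the proposition.
\end{proof}

\subsection{A domain of fixed size}

\begin{theorem}\label{thm:collapse}
A flat sheet collapses analytically in dimension $k$.
\end{theorem}
\begin{proof}
Choose $T$ so that $|e^{TL}w^-|\le\frac14|w^-|$ for all $w^-$. Then choose $\epsilon\le\min(\epsilon_2,\epsilon_T)$ small. For large $\tau_0$, set
\[
\tau_i=\tau_0+iT,\qquad d_0=2e^{-\tau_0/100},\qquad d_{i+1}=(1-e^{-\gamma\tau_i})d_i.
\]
Then $d_i\searrow d_\infty\ge d_0/2$. By flatness, $E(d_0,\tau_0)\to0$ as $\tau_0\to\infty$.

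We show by induction that $E(d_i,\tau_i)\le\epsilon$. Assume this up to index $i$, and let $s_i=\sup_{\Omega_{d_i}}|w^-(\tau_i)|$. By Proposition \ref{prop:key},
\[
|w(\tau_i)|\le Cs_i+e^{-\gamma\tau_i}\qquad\text{on }\Omega_{d_{i+1}}.
\]
Apply Lemma \ref{lem:slice} with $\ell=(d_i-d_{i+1})/r(\tau_i)\ge e^{\gamma\tau_i}$. It gives
\[
s_{i+1}\le\big(\tfrac14+C_T\epsilon\big)s_i+C_Te^{-\gamma\tau_i}\le\tfrac12s_i+C_Te^{-\gamma\tau_i}.
\]
It also gives, on $\Omega_{d_{i+1}}\times[\tau_i,\tau_{i+1}]$,
\[
|\zeta(\tau)-\zeta(\tau_i)|+|w(\tau)|\le C_T(s_i+e^{-\gamma\tau_i}).
\]
Summing these estimates,
\[
E(d_{i+1},\tau_{i+1})\le C_T\Big(E(d_0,\tau_0)+\sum_{l\ge0}e^{-\gamma\tau_l}\Big).
\]
This is less than $\epsilon$ when $\tau_0$ is large, which closes the induction.

The sheet is therefore a tube over $|z|<d_\infty$ for all $\tau\ge\tau_0$. Moreover $\sum s_i<\infty$, so $u\to(\zeta_\infty,0)$ uniformly on $\Omega_{d_\infty}$. Consequently $\mathsf B$ converges uniformly on $\Omega_{d_\infty/2}$. By \eqref{eq:cv}, $c$ converges there to a holomorphic map $c_\infty$, and $r^{-1}(c-c_\infty)$ also converges. Near $0$, the image of the sheet under $X_0$ is thus the real-analytic graph
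\[
\mathcal R=\{(c_\infty(z),z):z\in\R^k,\ |z|<d_\infty/2\}.
\]
At $y=(c_\infty(z),z)$, the rescaled flow converges to a tube with constant data $(\zeta_\infty(z),0)$. This limit is a shrinker with compact slices, and it is invariant under translations by $T_y\mathcal R$.
\end{proof}

\section{Structure of the singular set}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
Take $\mathcal Z_k$ as in Lemma \ref{lem:thick}, and let $x\in\cS\setminus\mathcal Z_k$. Pass to a subsequence of the scales $\rho_i$ along which all sheets converge. By that lemma, each limit splits off $\R^k$. If a limit is $\Gamma\times\R^k$ with $\Gamma$ closed and integrable, then the sheet is flat by Proposition \ref{prop:flat}. Theorem \ref{thm:collapse} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x\in\cS\setminus\mathcal Z_{n-1}$. By Theorem \ref{thm:strata} and Lemma \ref{lem:sheet}, each sheet at $x$ has a blowup $\Gamma\times\R^{n-1}$, where $\Gamma$ is a connected, properly immersed shrinking curve. Such a curve is a line or is closed \cite{AL}. If it is a line, the sheet has bounded curvature near $x$, by Lemma \ref{lem:sheet}. If it is closed, it is integrable by Lemma \ref{lem:integrable}, and the sheet collapses analytically. So near $x$, the set $\cS$ is a finite union of embedded analytic $(n-1)$-manifolds through $x$.

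In a small neighbourhood of $x$, any two of these manifolds either coincide or meet in a set of dimension at most $n-2$. Let $\cS_{\rm an}$ be the set of points near which $\cS$ is an embedded analytic $(n-1)$-manifold. It is relatively open in the compact set $\cS$. Its complement is covered by $\mathcal Z_{n-1}$ and countably many of these intersections.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mc}]
The blowups of a sheet are connected and have $H\ge0$, bounded curvature and Euclidean volume growth. By Huisken's classification \cite{H93}, each is a plane or a product $\Gamma\times\R^k$, where $\Gamma$ is a round sphere or a closed shrinking curve. Planes do not occur for a singular sheet, by Lemma \ref{lem:sheet}. The blowups with different values of $k$ form disjoint compact families, and the set of all blowups of the sheet is connected. So only one value of $k$ occurs. Now apply Lemma \ref{lem:integrable} and Theorem \ref{thm:strata}.
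\end{proof}

\appendix

\section{Propagation of smallness}

The following form of the three circles theorem was used in Proposition \ref{prop:key}.

\begin{lemma}\label{lem:propagate}
There are $c_\mu,C_\mu>0$ with the following property. Let $f$ be holomorphic on $\Omega_d$, with $|f|\le1$ on $\Omega_d$ and $|f|\le\eta<1$ on $B_{\mu d/16}$. Then for $0<\xi<\frac12$,
\[
|f|\le\eta^{\,c_\mu\xi^{C_\mu}}\qquad\text{on }\Omega_{(1-\xi)d}.
\]
\end{lemma}
\begin{proof}
Fix $z\in\Omega_{(1-\xi)d}$. For $0\le s\le1$, the ball of radius $R(s)=\mu d\,(1-s(1-\xi))$ about $sz$ lies in $\Omega_d$. Suppose $|f|\le\eta'$ on the concentric ball of radius $R(s)/16$. The three circles theorem, applied on complex lines through $sz$, gives $|f|\le(\eta')^{1/4}$ on the concentric ball of radius $R(s)/2$. That ball contains the ball of radius $R(s')/16$ about $s'z$, where $s'=\min(1,s+R(s)/4d)$. Until $s'=1$, each such step reduces $R$ by a fixed factor. So we pass from $s=0$ to $s=1$ in at most $C\log(1/\xi)$ steps.
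\end{proof}

\end{document}
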